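\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}\newcommand{\M}{\mathcal{M}}\newcommand{\Sm}{\mathcal{S}}\newcommand{\K}{\mathcal{K}}
\newcommand{\hh}{\mathfrak{h}}\newcommand{\D}{\mathfrak{D}}\newcommand{\ga}{\gamma}\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm{d}}\newcommand{\iu}{\mathrm{i}}
\newcommand{\norm}[1]{\left\|#1\right\|}\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ran}{Ran}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Av}{Av}

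\begin{document}
\title{The Chern marker determines the optimal decay\\ of generalized Wannier bases in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast a generalized Wannier basis of a \emph{non-periodic} gapped quantum system can decay, in any dimension $d$, for systems without arbitrarily large voids. Theorem \ref{main} states that either there is an exponentially localized basis, or the optimal exponent of power-law decay is $(d+k+\delta)/2$. Here $k$ is the lowest degree of a non-trivial Chern current, and $\delta\in[0,1]$ is the rate at which the Chern marker of degree $k$, averaged over large cubes, tends to zero. Periodic systems have $\delta=0$. Without periodicity the optimal exponents fill intervals separated by forbidden gaps; for $d=3$ they fill $[5/2,3]$. The proof rests on a renormalization equation in the $K$-theory of a Roe-type algebra containing all length scales at once.
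\end{abstract}

\section{Introduction}

The decay of Wannier functions controls the accuracy of real-space descriptions of an insulator, and it is limited by topology. For periodic systems in dimension two and three this limitation is well understood. Either the Chern numbers vanish and there is an exponentially localized Wannier basis \cite{Panati}, or no Wannier basis has a finite second moment \cite{MPPT}. In the second case the best pointwise decay is $|x|^{-2}$ for $d=2$ and $|x|^{-5/2}$ for $d=3$, as shown by Becker, Tao and Yang \cite{BTY1,BTY2}.

Without periodicity one works with generalized Wannier bases (GWB) \cite{NN}. Marcelli, Moscolari and Panati \cite{MMP} conjectured that the dichotomy persists for $d=2$, and proved that enough algebraic localization forces the Chern marker to vanish. Lu and Stubbs lowered the required threshold \cite{LS2} and upgraded algebraic to exponential localization \cite{LS1}. Recently Bols \cite{Bols} proved the converse on $\Z^2$: a vanishing Chern number yields an exponentially localized GWB.

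A second approach uses coarse geometry. Ludewig and Thiang \cite{LT} showed that the class of a projection in the $K$-theory of the Roe algebra obstructs rapid decay. Rossi and Panati \cite{RP} proved that this class vanishes as soon as a GWB is $s$-localized for some $s>d/2$. However, the Roe class is always zero for odd $d$, so it does not see a stack of Chern layers in $\R^3$. None of these results says which decay \emph{can} be achieved by a non-periodic system that is topologically non-trivial.

In this paper we answer that question in every dimension. The optimal exponent is
\[
t_*=\tfrac12\,(d+k+\delta),
\]
where $k$ and $\delta$ are computed from the projection by explicit traces. For $k=2$, $\delta=0$ one recovers the periodic exponents $2$ and $5/2$. The term $\delta$ has no periodic counterpart. For instance, a three-dimensional insulator with Chern layers at the heights $1,4,9,16,\dots$ has zero bulk Hall conductivity, yet its optimal exponent is $11/4$. The existence part of the theorem assumes that the system has no arbitrarily large voids, and at the critical exponent it may lose a factor $\sqrt{\log|x|}$.

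The main idea is that decay like $|x|^{-t}$ corresponds to describing the topology of the system, at each length scale $R$, with $O(R^{2(d-t)})$ states per cube of side $R$. We express this as one equation in $K$-theory, and show that both the Wannier bases and the Chern markers are governed by it.

Several tools come from earlier work. Chern characters from uniform Roe algebras to the uniformly finite homology of Block and Weinberger \cite{BW} were studied by Engel \cite{Engel}. We need an integral version which is uniform over scales, and we prove it using descent equations in the style of Kitaev and of Kapustin and Spodyneiko \cite{KS}. Cancellation by means of a small full projection is an idea of Rieffel \cite{Rieffel2}. The scale-by-scale construction resembles entanglement renormalization \cite{Vidal}, and Haar-type matrices are a classical device, due to Olevskii, for spreading a few vectors over many.

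\section{Preliminaries and main result}

\subsection{Localized projections and generalized Wannier bases}

We work in $\ell^2(\Z^d;\hh)$, with $\hh$ separable and infinite-dimensional. The choice $\hh=L^2([0,1)^d)$ gives $L^2(\R^d)$, and tight-binding spaces $\ell^2(\Z^d;\C^N)$ are subspaces. We denote by $\chi_x$ and $\chi_\Lambda$ the projections onto a site $x$ and a set $\Lambda$. We write $T_{xy}=\chi_xT\chi_y$, $X_i=\sum_xx_i\chi_x$ and $\jp{x}=(1+|x|^2)^{1/2}$. The trace and Hilbert--Schmidt norms are $\norm{\cdot}_1$ and $\norm{\cdot}_2$.

\begin{dfn}
An orthogonal projection $P$ is \emph{exponentially localized} if $\norm{P_{xy}}_2\le Ce^{-\beta|x-y|}$ for some $\beta>0$. It is \emph{nowhere sparse} if there is $L$ such that $\norm{P\chi_\Lambda}$ is bounded away from zero as $\Lambda$ ranges over the cubes of side $L$.
\end{dfn}

The first condition holds for Fermi projections of gapped finite-range Hamiltonians, and for projections on $L^2(\R^d)$ with an exponentially bounded integral kernel, such as those of \cite{MMP}. The second holds for every non-zero periodic projection.

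\begin{dfn}
A \emph{GWB} for $P$ is an orthonormal basis $\{\psi_\ga\}_{\ga\in\D}$ of $\Ran P$ indexed by a uniformly discrete set $\D\subset\R^d$. It has \emph{decay rate} $t$ if
\[
\norm{\chi_x\psi_\ga}\le C\jp{x-\ga}^{-t}\qquad\text{for all }x,\ga .
\]
It is \emph{exponentially localized} if the same holds with $Ce^{-b|x-\ga|}$, $b>0$, on the right. It is \emph{$s$-localized} if $\sup_\ga\norm{\jp{X-\ga}^s\psi_\ga}<\infty$. We let $t_*(P)$ be the supremum of the decay rates of all GWBs for $P$.
\end{dfn}

If $P$ has an exponentially bounded kernel, then $\psi_\ga=P\psi_\ga$ shows that decay rate $t$ is equivalent to the pointwise bound $|\psi_\ga(x)|\le C\jp{x-\ga}^{-t}$. Decay rate $t$ implies $s$-localization for all $s<t-d/2$.

\subsection{Chern markers and Chern currents}

Let $k=2m\ge2$ and $I=\{i_1<\dots<i_k\}\subset\{1,\dots,d\}$. The \emph{Chern marker} of $P$ in a cube $\Lambda\subset\Z^d$ is
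\[
C_I(\Lambda)=\frac{(2\pi\iu)^m}{m!\,|\Lambda|}\sum_{\pi\in S_k}\sgn(\pi)\Tr\Big(\chi_\Lambda P\,[X_{i_{\pi(1)}},P]\cdots[X_{i_{\pi(k)}},P]\Big).
\]
For periodic $P$ it converges, as $\Lambda$ grows, to the usual Chern number in the directions $I$ \cite{PS}.

The markers are averages of a conserved current. A \emph{$k$-chain} is a real function $c(x,I)$ on the oriented faces $x+[0,1]^I$, with $x\in\Z^d$ and $|I|=k$. We write $\partial$ for the cubical boundary and $\norm c$ for the supremum norm. With $\lambda(u)=\min\{\max\{u,0\},1\}$, consider the Whitney forms on $\R^d$
\[
\omega_{x,I}(u)=\prod_{i\notin I}\big(\lambda(u_i-x_i+1)-\lambda(u_i-x_i)\big)\bigwedge_{i\in I}\di\lambda(u_i-x_i).
\]
To an oriented affine simplex we associate the chain $\Phi[x_0,\dots,x_k](x,I)=\int_{[x_0,\dots,x_k]}\omega_{x,I}$. By Stokes' theorem $\Phi$ commutes with boundaries.

\begin{dfn}
For $k=2m\ge0$, the \emph{Chern current} of degree $k$ is the bounded $k$-chain
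\begin{equation}\label{J}
J_k(P)=\frac{k!\,(2\pi\iu)^m}{m!}\sum_{x_0,\dots,x_k}\tr\big(P_{x_0x_1}P_{x_1x_2}\cdots P_{x_kx_0}\big)\,\Phi[x_0,\dots,x_k].
\end{equation}
\end{dfn}

Reversing the order of the vertices shows that $J_k$ is real, and we shall see that $\partial J_k=0$. The current $J_0(x)=\tr P_{xx}$ is the particle density. For $k\ge2$ and a cube $\Lambda$ of side $R$,
\begin{equation}\label{average}
\frac1{|\Lambda|}\sum_{x\in\Lambda}J_k(x,I)=C_I(\Lambda)+O(R^{-1}).
\end{equation}
Indeed, $\sum_x\omega_{x,I}=\di u_I$, so the $I$-components of $\Phi[x_0,\dots,x_k]$ add up to $\det\big((x_a-x_{a-1})_{i_b}\big)/k!$. Expanding the commutators in $C_I$ produces the same determinant. The error comes from the simplices near the boundary of $\Lambda$.

\begin{dfn}
The projection $P$ is \emph{unobstructed} if, for each even $k\ge2$, the current $J_k(P)$ is the boundary of a bounded chain. Otherwise its \emph{obstruction degree} is the least even $k\ge2$ for which this fails. Its \emph{marker exponent} $\delta$ is then the supremum of the $\theta\in[0,1]$ for which
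\begin{equation}\tag{M$_\theta$}
|C_I(\Lambda)|\le CR^{-\theta}\quad\text{for all }|I|=k,\text{ all }R\ge1\text{ and all cubes }\Lambda\text{ of side }R.
\end{equation}
\end{dfn}

Condition (M$_0$) always holds. A cycle of degree $d$ is a constant, so $\delta=0$ when $k=d$.

\subsection{Main result}

\begin{thm}\label{main}
Let $d\ge1$ and let $P$ be an exponentially localized, nowhere sparse projection. If $P$ is unobstructed, it admits an exponentially localized GWB. Otherwise, let $k$ be its obstruction degree and $\delta$ its marker exponent. Then
\[
t_*(P)=\frac{d+k+\delta}{2}.
\]
More precisely, in the obstructed case the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item If \emph{(M$_\theta$)} holds for some $\theta\in[0,1]$ and $t=(d+k+\theta)/2$, there is a GWB with
\[
\norm{\chi_x\psi_\ga}\le C\jp{x-\ga}^{-t}\sqrt{\log(2+|x-\ga|)}.
\]
The logarithm can be omitted if $t=d$.
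\item If $0<\theta<1$ and some GWB has decay rate $(d+k+\theta)/2$, then \emph{(M$_\theta$)} holds.
\item No GWB has a decay rate larger than $\min\{d,(d+k+1)/2\}$.
\end{enumerate}
\end{thm}

Parts (ii) and (iii) do not use that $P$ is nowhere sparse. For lattice models with $d=2$, the first assertion is contained in \cite{Bols}.

\begin{cor}\label{values}
The finite values taken by $t_*$ on exponentially localized, nowhere sparse projections in dimension $d$ are exactly the points of the intervals
\[
\Big[\frac{d+k}2,\frac{d+k+1}2\Big],\qquad k\text{ even},\quad 2\le k<d,
\]
together with the point $d$ if $d$ is even. Each value is taken by the Fermi projection of a gapped finite-range Hamiltonian.
\end{cor}

For $d=2,3,4,5$ these sets are $\{2\}$, $[\frac52,3]$, $[3,\frac72]\cup\{4\}$ and $[\frac72,4]\cup[\frac92,5]$. We also prove that an $s$-localized GWB with $s>d/2$ can always be replaced by an exponentially localized one (Proposition \ref{trivial}). The examples with $t_*=d$ show that this threshold, which is that of \cite{RP}, cannot be lowered in any dimension $d\ge2$.

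\subsection{Application to physically relevant models}

\emph{Layered materials.} Let $P=\bigoplus_{z\in\Z}P^{(z)}$ on $\ell^2(\Z^3;\C^2)$. Each $P^{(z)}$ is one of finitely many periodic gapped bands on $\Z^2$, with Chern number $n(z)$. The only non-zero component of $J_2$ is $J_2(x,\{1,2\})=n(x_3)$. Define $F$ by $F(z+1)-F(z)=n(z)$.

If $F$ is bounded, then $J_2$ is the boundary of the $3$-chain $\pm F$. Conversely, suppose $J_2=\partial b$ with $b$ bounded. Averaging $b$ over $x_1,x_2$ with an invariant mean gives a bounded primitive of $n$, so $F$ is bounded. For unbounded $F$, Theorem \ref{main} gives
\[
t_*(P)=3-\frac\kappa2,\qquad \kappa=\limsup_{R\to\infty}\frac{\log\sup_z|F(z+R)-F(z)|}{\log R}.
\]
Suppose for example that $n(z)=1$ at the heights $\lfloor l^a\rfloor$, $l\in\N$, with $a\ge1$, and $n(z)=0$ elsewhere. Then $t_*=3-\frac1{2a}$. For the heights $2^l$ one gets $t_*=3$. If the $n(z)$ are independent fair signs, arbitrarily long constant runs occur and $t_*=5/2$ almost surely, although the mean Hall conductivity is zero. All these projections are Roe trivial, since $d$ is odd.

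\emph{Disordered crystals.} Proposition \ref{chern} and \eqref{average} show that $k$ and $\delta$ depend only on a $K$-theory class of $P$. They are therefore unchanged by local perturbations which keep the gap open. For a periodic projection the currents are constant and equal to the Chern numbers. Hence such a perturbation of a crystal, if nowhere sparse, has $t_*=(d+k)/2$, where $k$ is the lowest degree of a non-zero Chern number of the crystal.

\section{Proofs}

\subsection{Proof of the main Theorem}

\paragraph{The algebras.}
An operator has \emph{finite propagation} if its blocks $T_{xy}$ vanish for $|x-y|$ large. Let $\A$ be the norm closure of the bounded finite propagation operators whose blocks have uniformly bounded rank. A projection in $\A$ is \emph{atomic} if it commutes with every $\chi_x$. A bounded integer-valued function $f$ on $\Z^d$ is a difference of rank functions of atomic projections, and so defines a class $[f]\in K_0(\A)$.

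Given a GWB, choose orthonormal vectors $e_\ga$ supported at the sites $\lfloor\ga\rfloor$ and put
\begin{equation}\label{V}
V=\sum_\ga|e_\ga\rangle\langle\psi_\ga|,\qquad V^*V=P,\qquad VV^*=G.
\end{equation}
Then $G$ is atomic, and the decay of the basis is the decay of $\norm{V_{xy}}$. Conversely, any partial isometry from $P$ to an atomic projection gives a GWB with the same decay, by choosing several separated centres in each unit cell.

To treat all scales together, fix $\alpha\ge0$ and put $w_j=2^{\lceil\alpha j\rceil}$ for $j\ge0$. Let $\M$ be the closure of the bounded sequences $(T_j)_{j\ge0}$ of operators with uniformly finite propagation. Let $\A_w\subset\M$ be the closed ideal generated by those whose blocks have rank $O(w_j)$. The component $j=0$ gives an inclusion $\iota:\A\to\A_w$. We shall use the criterion
\begin{equation}\label{criterion}
T\in\M,\quad\norm{(T_j)_{xy}}_2^2\le Cw_j\quad\Longrightarrow\quad T\in\A_w .
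\end{equation}
To prove it, note that $T$ is the norm limit of its Fej\'er means, which have finitely many diagonals, and that each block is within $\eps$ of an operator of rank at most $Cw_j/\eps^2$.

Call $T$ \emph{smooth} if $\norm{(T_j)_{xy}}+w_j^{-1}\norm{(T_j)_{xy}}_1\le C_\mu\jp{x-y}^{-\mu}$ for all $\mu$. The smooth elements form a dense Fr\'echet subalgebra $\Sm_w$ of $\A_w$. It is an ideal in the algebra of smooth vectors for conjugation by $e^{\iu v\cdot X}$ on $\M$, and hence is closed under holomorphic functional calculus. So $K$-classes, and equivalences between smooth projections, can be represented smoothly.

Let $E\in\A_w$ be a projection which commutes with the $\chi_x$ and has rank $w_j$ at each site of scale $j$. It is full. Hence each class in $K_0(\A_w)$ has the form $[p]-[e]$, where $e$ is a multiple of $E$ and $p$ is a smooth subprojection of a multiple of $E$. Projections with the same class become equivalent after adding a multiple of $E$.

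Everything said about $\A_w$ applies also to $\A$, which is the case of a single scale. An exponentially localized $P$ is a smooth element of $\A$, because $P=P^2$.

\paragraph{Coarse graining.}
Grouping each cube $2x+\{0,1\}^d$ into the single site $x$, and identifying $\hh^{2^d}$ with $\hh$, turns an operator $T$ into an operator $\rho T$. Define an endomorphism $\Theta$ of $\M$, which preserves $\A_w$, by
\[
(\Theta T)_0=0,\qquad(\Theta T)_j=\rho T_{j-1}.
\]
We also write $\rho$ for the map on chains induced by $x\mapsto\lfloor x/2\rfloor$. It is the tensor product of one-dimensional maps which collapse the edges $[2y,2y+1]$ and send $[2y+1,2y+2]$ to $[y,y+1]$. In the opposite direction, let $\sigma$ be the tensor product of the chain maps
\[
[y]\mapsto\tfrac12[2y]+\tfrac12[2y+1],\qquad[y,y+1]\mapsto\tfrac12[2y,2y+1]+[2y+1,2y+2]+\tfrac12[2y+2,2y+3].
\]
On $\ell$-chains we have
\begin{equation}\label{norms}
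\norm{\rho c}\le2^{d-\ell}\norm c,\qquad\norm{\sigma c}\le2^{\ell-d}\norm c,\qquad\sigma\rho-1=\partial h+h\partial,
\end{equation}
where $h$ is a bounded operator provided by Lemma \ref{homotopy}.

Let $H^w_\ell$ be the homology of the complex of sequences of chains $(c_j)$ with $\norm{c_j}=O(w_j)$. The maps $\iota$ and $\Theta$ act on it by the same formulas as above. The next two results are proved in Section \ref{technical}.

\begin{prop}\label{chern}
For a smooth projection $p$, the chains $J_\ell(p)=(J_\ell(p_j))_j$ are cycles. Their classes define an injective homomorphism
\[
\ch:K_0(\A_w)\to\bigoplus_{\ell\text{ even}}H^w_\ell,
\]
which commutes with $\Theta$. It is surjective for $d$ odd. For $d$ even its image consists of the classes whose component of degree $d$ is integer-valued. Every class in $H_0^w$ has an integer-valued representative. Apart from the statement on $\Theta$, the same holds for $\A$.
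\end{prop}

\begin{lemma}\label{cancel}
Let $P$ be exponentially localized and nowhere sparse. If $P'$ is a projection over $\A$ with $[P']=[P]$, then $P$ and $P'$ are Murray--von Neumann equivalent.
\end{lemma}

Note that $\ch[f]$ is the class of $f$ in degree $0$ and vanishes in higher degrees. Note also that
\begin{equation}\label{gauss}
\text{the average of }\partial b\text{ over a cube of side }R\text{ is }O(\norm b/R).
\end{equation}
If $P$ is nowhere sparse, the inequality $\Tr(\chi_\Lambda P)\ge\norm{P\chi_\Lambda}^2$ gives $c_0>0$ such that $J_0(P)$ has average at least $c_0$ on all large cubes.

\paragraph{The unobstructed case.}

\begin{prop}\label{trivial}
If an exponentially localized $P$ has an $s$-localized GWB with $s>d/2$, then it is unobstructed and has an exponentially localized GWB. If $P$ is unobstructed and nowhere sparse, then it has an exponentially localized GWB.
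\end{prop}

\begin{proof}
We first show that, under either hypothesis, $P$ is equivalent in $\A$ to an atomic projection $G$.

For the first hypothesis we use the estimate of \cite{RP}. Let $V^R$ be obtained from \eqref{V} by restricting each $\psi_\ga$ to $|y-\ga|\le R$. By the Cauchy--Schwarz inequality,
\[
\norm{(V-V^R)\varphi}^2\le C\sum_\ga\sum_{|y-\ga|>R}\jp{y-\ga}^{-2s}\norm{\chi_y\varphi}^2\le C'R^{d-2s}\norm\varphi^2 .
\]
Thus $V\in\A$ and $[P]=[G]$. In particular $P$ is unobstructed.

Under the second hypothesis, Proposition \ref{chern} gives $[P]=[f]$ with $f$ homologous to $J_0(P)$. By \eqref{gauss}, $f$ has a positive sum on each cube of a partition of $\Z^d$ into large equal cubes. Moving this sum to one site of the cube does not change $[f]$. Hence $[P]=[G]$ with $G$ atomic, and Lemma \ref{cancel} applies.

Now let $V\in\A$ implement the equivalence, and choose $V'$ of finite propagation with $\norm{V-V'}<1/2$. Then $Z=GV'P$ is invertible from $\Ran P$ to $\Ran G$ and has exponentially decaying blocks. By the Combes--Thomas estimate, so has $(ZZ^*+1-G)^{-1/2}Z$. This is a partial isometry from $P$ to $G$.
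\end{proof}

\paragraph{The renormalization equation.}
We say that $P$ satisfies (R$_\alpha$) if there are $\xi\in K_0(\A_w)$ and a bounded $f:\Z^d\to\Z$ such that
\begin{equation}\tag{R$_\alpha$}
\xi-\Theta\xi=\iota\big([P]-[f]\big).
\end{equation}
The next four propositions relate this equation, in both directions, to Wannier bases and to markers. In all of them $P$ is exponentially localized.

\begin{prop}\label{basisR}
If $P$ has a GWB with decay rate $t\in(d/2,d]$, then \emph{(R$_\alpha$)} holds with $\alpha=2(d-t)$.
\end{prop}

\begin{proof}
Let $V,G$ be as in \eqref{V}. Fix $\phi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball, and set $(V_R)_{xy}=\phi((x-y)/R)V_{xy}$. The operator $V_R$ has propagation $O(R)$. It is bounded uniformly in $R$, being an integral of the operators $e^{\iu v\cdot X/R}Ve^{-\iu v\cdot X/R}$ against the Fourier transform of $\phi$.

The blocks of $D_R=V-V_R$ have bounded rank, vanish for $|x-y|\le R$, and are $O(\jp{x-y}^{-t})$. So for every cube $\Lambda$ of side $R$,
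\begin{equation}\label{HS}
\norm{\chi_\Lambda D_R}_2^2+\norm{D_R\chi_\Lambda}_2^2\le CR^d\,R^{d-2t}=CR^\alpha .
\end{equation}
The same bound holds with $D_{R/2}$ in place of $D_R$. Consider the elements of $\M$
\[
p=(\rho^jP)_j,\qquad g=(\rho^jG)_j,\qquad v=(\rho^jV_{2^j})_j .
\]
We have
\[
P-V_R^*V_R=V^*D_R+D_R^*V_R,\qquad G-V_RV_R^*=D_RV^*+V_RD_R^*,\qquad V_R-V_{R/2}=D_{R/2}-D_R.
\]
By \eqref{HS} and \eqref{criterion}, the elements $v^*v-p$, $vv^*-g$ and $v-\Theta v$ belong to $\A_w$.

The triple $(p,g,v)$ is therefore a relative $K$-cycle. By excision it defines a class $\xi\in K_0(\M,\M/\A_w)\cong K_0(\A_w)$, which depends on $v$ only modulo $\A_w$ \cite[Section 4.3]{HR}. On the scales $j\ge1$ the triple agrees with $(\Theta p,\Theta g,\Theta v)$ modulo $\A_w$. On the scale $j=0$ both projections lie in $\A$, so that component has class $[P]-[G]$. Thus $\xi=\Theta\xi+\iota([P]-[G])$.
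\end{proof}

\begin{prop}\label{Rmarker}
Assume \emph{(R$_\alpha$)}. Let $\ell\ge2$ be even and $\theta=d-\alpha-\ell$. If $\theta>1$, then $J_\ell(P)$ is the boundary of a bounded chain. If $0<\theta<1$, its averages over cubes of side $R$ are $O(R^{-\theta})$.
\end{prop}

\begin{proof}
Represent the degree $\ell$ component of $\ch\xi$ by cycles $(c_j)$. Equation (R$_\alpha$) gives chains $b_j$ with
\[
c_0-J_\ell=\partial b_0,\qquad c_j-\rho c_{j-1}=\partial b_j\quad(j\ge1),\qquad\norm{c_j}+\norm{b_j}\le C2^{j\alpha}.
\]
By \eqref{norms}, $c_{j-1}=\sigma c_j-\partial(\sigma b_j+hc_{j-1})$. Iterating,
\[
J_\ell=\sigma^nc_n-\partial B_n,\qquad B_n=b_0+\sum_{j=1}^n\sigma^{j-1}(\sigma b_j+hc_{j-1}).
\]
Again by \eqref{norms}, $\norm{\sigma^nc_n}\le C2^{-n\theta}$, and the $j$-th term of $B_n$ has norm at most $C2^{j(1-\theta)}$. If $\theta>1$, let $n\to\infty$. If $0<\theta<1$, then $\norm{B_n}\le C2^{n(1-\theta)}$, and we conclude by \eqref{gauss} with $2^n\le R<2^{n+1}$.
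\end{proof}

\begin{prop}\label{markerR}
If $P$ has obstruction degree $k$ and satisfies \emph{(M$_\theta$)} with $\theta\in[0,1]$, then \emph{(R$_\alpha$)} holds with $\alpha=d-k-\theta\in[0,d-2]$.
\end{prop}

\begin{proof}
We have $\alpha\ge0$ because $\theta=0$ when $k=d$. Let $\tau_v$ denote translation of chains by $v$, and let $\Av_j$ be the mean of the $\tau_v$ over $v\in\{0,\dots,2^j-1\}^d$. By (M$_\theta$) and \eqref{average}, $\norm{\Av_jJ_k}\le C2^{-j\theta}$.

If $c$ is a cycle, then $\tau_vc-c$ is the boundary of the chain swept out by moving $c$ along a lattice path from $0$ to $v$. This chain has norm at most $|v|_1\norm c$. Since $\Av_j$ is the mean of $\tau_v\Av_{j-1}$ over $v\in\{0,2^{j-1}\}^d$, we get
\[
\Av_jJ_k-\Av_{j-1}J_k=\partial\beta_j,\qquad\norm{\beta_j}\le C2^{j(1-\theta)}.
\]
For even $\ell$ define the cycles
\[
c_j^\ell=0\quad(\ell<k),\qquad c_j^k=\rho^j\Av_jJ_k,\qquad c_j^\ell=\rho^jJ_\ell\quad(\ell>k).
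\]
By \eqref{norms} they are all $O(2^{j\alpha})$, and so are the chains $\rho^j\beta_j$. If $d$ is even, $c^d_j$ is the constant $J_d$, which is an integer by Proposition \ref{chern}. The same proposition then gives $\xi\in K_0(\A_w)$ whose Chern character is represented by these cycles.

On the scales $j\ge1$, the difference $c_j^\ell-\rho c^\ell_{j-1}$ is $\partial\rho^j\beta_j$ for $\ell=k$ and zero otherwise. On the scale $j=0$, $c_0^\ell$ is homologous to $J_\ell$ for every $\ell\ge2$, by the definition of $k$. Choose an integer-valued $f$ homologous to $J_0$. Then the two sides of (R$_\alpha$) have the same Chern character, and so they are equal.
\end{proof}

\begin{prop}\label{Rbasis}
Let $P$ be nowhere sparse and satisfy \emph{(R$_\alpha$)} with $0\le\alpha\le d-1$. Then it has a GWB with $\norm{\chi_x\psi_\ga}\le C\,\Omega(|x-\ga|)$, where
\[
\Omega(r)=\jp r^{-(d-\alpha/2)}\big(1+\alpha\log(2+r)\big)^{1/2}.
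\]
\end{prop}

\begin{proof}
We identify the site $x$ of scale $j$ with the cube $2^j(x+[0,1)^d)$, and call it a \emph{$j$-cube}.

\emph{Step 1: one scale at a time.} Write $\xi=[p]-[e]$, where $p\le F$ is smooth and $e,F$ are multiples of $E$. On the scales $j\ge1$, equation (R$_\alpha$) gives a multiple $r$ of $E$ and a smooth equivalence between $\Theta p\oplus e\oplus r$ and $p\oplus\Theta e\oplus r$. Since $\rho$ only regroups sites, this is a sequence of unitaries
\[
U_j:\Ran p_{j-1}\oplus\Ran e_j\oplus\Ran r_j\to\Ran p_j\oplus\Ran e_{j-1}\oplus\Ran r_j,\qquad j\ge1.
\]
Their blocks decay faster than any power of the distance measured in units of $2^j$, uniformly in $j$.

Put $g_j=2^dw_{j-1}/w_j$. As $0\le\alpha\le d-1$, this is an integer between $2$ and $2^d$. Fix $N\ge2$ such that $F_j\oplus e_j\oplus r_j$ has rank at most $Nw_j$ at each site. Enlarging $r_j$, and extending $U_j$ by the identity, we may assume that this rank is exactly $Nw_j(g_j-1)$.

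\emph{Step 2: all scales together.} Fix $n\ge1$, to be chosen in Step 5. From now on constants may depend on $n$. Put
\[
\K=\bigoplus_{j>n}\Ran(F_j\oplus e_j\oplus r_j).
\]
Split $F_j=p_j\oplus(F_j-p_j)$. The direct sum over $j>n$ of the $U_j$ and of the identities on $\Ran(F_j-p_j)$ is a unitary
\[
W:\Ran p_n\oplus\K\to\Ran e_n\oplus\K .
\]
We extend it by zero on $\Ran(F_n-p_n)$. It connects only equal or adjacent scales. Its block between a $j$-cube and a cube at distance $2^jD$ has norm at most $C_\mu\jp D^{-\mu}$, for every $\mu$.

\emph{Step 3: flattening the matrix elements.} Fix an orthonormal basis in the fibre of each cube of the target of $W$. We claim that there are orthonormal bases in the fibres of the domain such that
\begin{equation}\label{flat}
|\jp{b,Wa}|\le C_\mu\jp D^{-\mu}\Big(\frac{\log 2w_j}{w_j}\Big)^{1/2}
\end{equation}
whenever $a$ is a basis vector in a $j$-cube $Q$ and $b$ is a basis vector at distance $2^jD$ from $Q$.

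For $j=n$ any basis will do. For $j>n$, the fibre over $Q$ has dimension $\nu\asymp w_j$, with $\nu\ge2$. Choose its basis at random with respect to Haar measure. For a fixed unit vector $z$ in the fibre and $\kappa>0$,
\[
\mathbb P\big(|\jp{z,a}|^2>\kappa/\nu\big)=(1-\kappa/\nu)_+^{\nu-1}\le e^{-\kappa/2}.
\]
Apply this to the normalized component of $W^*b$ in $Q$, with $\kappa=C_1(\log2w_j+D)$. For each cube of scale $j$ or $j\pm1$ there are $O(w_j^2)$ pairs $(a,b)$. If $C_1$ is large, independently of $j$ and $Q$, the sum of all these probabilities is less than one. So some basis over $Q$ satisfies \eqref{flat}. The conditions for different $Q$ involve different bases, which proves the claim.

\emph{Step 4: realizing $\K$ at scale $n$.} Let $\mathcal L$ be the Hilbert space with $Nw_n$ orthonormal basis vectors in each $n$-cube. Call them the scaling vectors of level $n$. We construct a Haar system in $\mathcal L$ by induction on $j>n$.

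A $j$-cube contains $2^dNw_{j-1}$ scaling vectors of level $j-1$. Split them into $Nw_j$ groups of $g_j$ vectors. The normalized sum of a group is a scaling vector of level $j$. An orthonormal basis of its complement in the span of the group gives $g_j-1$ wavelets of level $j$.

A basis vector $u$ of $\mathcal L$ overlaps exactly one scaling vector of level $j$, with coefficient
\[
(g_{n+1}\cdots g_j)^{-1/2}\le C2^{j(\alpha-d)/2}.
\]
This tends to zero, so the wavelets form an orthonormal basis of $\mathcal L$. Moreover, $u$ overlaps at most $2^d$ wavelets of level $j$. They all belong to the $j$-cube containing $u$, and the coefficients are at most $C2^{j(\alpha-d)/2}$.

Each $j$-cube carries $Nw_j(g_j-1)$ wavelets, which is the dimension of the corresponding fibre of $\K$. Identify the wavelets with the bases of Step 3, separately in the domain and in the target. Then $W$ becomes a unitary
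\[
T:\Ran p_n\oplus\mathcal L\to\Ran e_n\oplus\mathcal L .
\]
By \eqref{flat} with $\mu>d$, its matrix elements between $n$-cubes at distance $r$ are bounded by
\begin{equation}\label{kernel}
C\sum_{j\ge n}2^{j(\alpha-d)}\,2^{-j\alpha/2}(1+\alpha j)^{1/2}\jp{2^{-j}r}^{-\mu}\le C\,\Omega(r).
\end{equation}

\emph{Step 5: finding $\mathcal L$ inside $\Ran P$.} Let $\hat p_n$ and $\hat e_n$ be the projections over $\A$ obtained by moving each site $x$ of scale $n$ to $2^nx$. The operation $S\mapsto\widehat{\rho^nS}$ is conjugation by an isometry of finite propagation, so it acts trivially on $K_0(\A)$. The component $j=0$ of (R$_\alpha$), together with $U_1,\dots,U_n$, therefore gives $[\hat p_n]-[\hat e_n]=[P]-[f]$. Hence
\[
[P]=[\hat p_n]+[f_n]
\]
for some bounded integer-valued $f_n$, which is homologous to $J_0(P)-J_0(\hat p_n)$.

The density of $\hat p_n$ is at most $Nw_n2^{-nd}$, which tends to zero. Choose $n$ such that $Nw_n2^{-nd}\le c_0/3$. By \eqref{gauss}, $f_n$ has average at least $c_0/3$ on the cubes of a partition whose side is a large multiple of $2^n$. Redistributing $f_n$ inside these cubes, we obtain $[f_n]=[G]$, where $G$ is atomic and has rank at least $Nw_n$ at every point of $2^n\Z^d$. So $\Ran G=\mathcal L\oplus\Ran G'$ with $G'$ atomic.

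By Lemma \ref{cancel} there is a smooth partial isometry $U$ from $P$ to $\hat p_n\oplus G$. Then $(T\oplus1_{G'})U$ is a partial isometry from $P$ to the atomic projection $\hat e_n\oplus G$. Its blocks are $O(\Omega(|x-y|))$, by \eqref{kernel} and the rapid decay of $U$. This gives the required GWB.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The unobstructed case is in Proposition \ref{trivial}. Let $P$ have obstruction degree $k$. Part (i) follows from Propositions \ref{markerR} and \ref{Rbasis}, since $d-\alpha/2=(d+k+\theta)/2$.

A GWB with decay rate $t>d$ is $s$-localized for some $s>d/2$, which Proposition \ref{trivial} excludes. If a GWB has decay rate $t\in(d/2,d]$, Propositions \ref{basisR} and \ref{Rmarker} apply with $\ell=k$ and $\theta=2t-d-k$. The case $\theta>1$ contradicts the definition of $k$, which proves (iii). The case $0<\theta<1$, together with \eqref{average}, proves (ii).

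Finally, (i) gives $t_*\ge(d+k+\delta)/2$. Suppose a larger rate were attained. Then $\delta<1$ by (iii), and (ii) would give (M$_\theta$) for some $\theta>\delta$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{values}]
By Theorem \ref{main} no other values occur. Given an even $k$ with $2\le k<d$ and $\delta\in[0,1]$, put $F(z)=|z|^{1-\delta}$ if $\delta<1$, and $F(z)=\log(1+|z|)$ if $\delta=1$. Let $c$ be the bounded cycle whose only non-zero component is
\[
c(x,\{1,\dots,k\})=F(x_d+1)-F(x_d).
\]
As $F$ is unbounded, averaging over $x_1,\dots,x_{d-1}$ with an invariant mean shows that $c$ is not the boundary of a bounded chain. Its largest average over cubes of side $R$ is of order $R^{-\delta}$ if $\delta<1$, and of order $R^{-1}\log R$ if $\delta=1$. For $k=d$ take $c=1$ instead.

By Proposition \ref{chern} there is a class $[p]-[e]\in K_0(\A)$ with Chern character $[c]$, where $p$ acts on some $\ell^2(\Z^d;\C^N)$. Approximate $1-2p$ by a self-adjoint operator of finite range, and add one decoupled filled orbital per site. The resulting Hamiltonian is gapped at zero, and its Fermi projection is exponentially localized and nowhere sparse. By \eqref{average} and \eqref{gauss}, it has obstruction degree $k$ and marker exponent $\delta$ (zero if $k=d$).
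\end{proof}

\subsection{Proofs of technical results}\label{technical}

\begin{proof}[Proof of Lemma \ref{cancel}]
Let $e_L$ be an atomic projection of rank one on $L\Z^d$ and rank zero elsewhere. It is full in $\A$, and $\mathcal B=e_L\A e_L\cong\ell^\infty(\Z^d)\rtimes\Z^d$. Projections over $\A$ thus correspond to finitely generated projective $\mathcal B$-modules, with $e_L$ corresponding to $\mathcal B$.

The algebra $\ell^\infty(\Z^d)$ has topological stable rank one. A crossed product by $\Z$ raises this rank by at most one, and the Bass stable rank is at most the topological one \cite[Theorems 7.1 and 2.3]{Rieffel1}. So $\mathcal B$ has Bass stable rank at most $d+1$. The Bass--Warfield cancellation theorem \cite{Warfield} then says that $M\oplus\mathcal B\cong M'\oplus\mathcal B$ implies $M\cong M'$, provided $M$ has a direct summand isomorphic to $\mathcal B^{d+1}$.

Since $P$ is nowhere sparse, for each $y\in\Z^d$ there is a unit vector $v_y$, supported within a fixed distance of $y$, with $\norm{Pv_y}\ge c>0$. Let $Z\in\A$ send the basis vector of $\Ran e_{L'}$ at $y\in L'\Z^d$ to $Pv_y$. For $L'$ large, the matrix $Z^*Z=(\jp{v_y,Pv_{y'}})$ is uniformly diagonally dominant, hence invertible. So $e_{L'}$ is equivalent to a subprojection of $P$.

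Take $L=(d+1)L'$. Then $P$ contains $d+1$ orthogonal copies of $e_L$. The equality $[P]=[P']$ means that $P\oplus e_L^{\oplus m}$ and $P'\oplus e_L^{\oplus m}$ are equivalent for some $m$. We can now cancel the $m$ copies one at a time.
\end{proof}

For the next lemma, a \emph{cell} is either a cubical face or an oriented simplex with vertices in $\Z^d$. Fix $\vartheta\in\{1,\frac12\}$. Call a linear map from cells to cubical chains \emph{tempered} if the image of a cell of diameter $D$ with a vertex $x$ is supported within distance $C(1+D)$ of $\vartheta x$, and has $\ell^1$-norm bounded by a polynomial in $D$. A tempered map extends to chains whose coefficients decay faster than any power of $D$, and sends them to bounded chains.

\begin{lemma}\label{homotopy}
Let $\varphi$ be a tempered chain map which sends each vertex to a chain of total mass zero. Then $\varphi=\partial h+h\partial$ with $h$ tempered.
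\end{lemma}

\begin{proof}
Consider a cubical cycle in a box of side $D$, with mass zero if its degree is zero. Contracting the box along one coordinate after another, we see that the cycle bounds a chain in the box whose $\ell^1$-norm is larger by a factor at most $dD$. By induction on the degree, define $h(c)$ as such a filling of the cycle $\varphi(c)-h(\partial c)$.
\end{proof}

Taking $\varphi=\sigma\rho-1$ gives the homotopy in \eqref{norms}.

\begin{proof}[Proof of Proposition \ref{chern}]
The proof for $\A$ is the same as for $\A_w$. For $0\le n\le d$, let $\A^n\subset\A_w$ be the subalgebra of elements commuting with $X_{n+1},\dots,X_d$, and let $\Sm^n=\A^n\cap\Sm_w$. Then $\A^{n+1}=\A^n\rtimes\Z$, where $\Z$ acts by the unit translation $\tau$ in the direction $n+1$. Let $H^n_k$ be the homology of the $O(w)$ chains supported on faces with $I\subset\{1,\dots,n\}$.

Elements of $H^n_n$ are $O(w)$ functions of $(j,x_{n+1},\dots,x_d)$. Let $\tilde H_n^n$ consist of the integer-valued ones, and put $\tilde H^n_k=H^n_k$ for $k\ne n$. We construct maps
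\begin{equation}\label{iso}
\ch:K_q(\A^n)\to\bigoplus_{k\equiv q\bmod2}\tilde H^n_k,\qquad q=0,1,2,
\end{equation}
and show by induction on $n$ that they are isomorphisms.

\emph{Step 1: the descent equation.} Let $p(\zeta)$ be a smooth family of projections in $e+M_N(\Sm^n)$, where $e$ is a constant scalar projection. Extend the fibre trace by $\tr1=0$; it remains a trace. We work at each scale separately.

Adjoin anticommuting variables $\eps_x$, $x\in\Z^d$, to the differential forms in $\zeta$. Identify $\eps_{x_0}\cdots\eps_{x_k}$ with the simplex $[x_0,\dots,x_k]$. The simplicial boundary is then the odd derivation $\partial=\sum_x\partial/\partial\eps_x$. Put
\[
a=p\Big(\sum_x\eps_x\chi_x\Big)p,\qquad\nabla=p\circ\di\circ p,\qquad\mathcal F_u=(\nabla+ua)^2=\nabla^2+u\,[\nabla,a]+u^2a^2,
\]
where the commutator is graded. Let $S_k$ be the part of $\Tr(ae^{\mathcal F_1})$ of degree $k+1$ in $\eps$. For $k\ge1$, let $T_k$ be the part of $\Tr e^{\mathcal F_1}$ of degree $k$ in $\eps$.

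Each coefficient is a finite sum of traces containing a factor $\chi_x$, so cyclicity may be used. The coefficient of a simplex of diameter $D$ is $O(w_j\jp D^{-\mu})$ for every $\mu$.

Since $\partial a=p$ and $[\nabla,p]=0$, we have $\partial\mathcal F_1=0$. Hence $\partial S_k=T_k$ for $k\ge1$. The transgression formula $\frac{\di}{\di u}\Tr e^{\mathcal F_u}=\di\Tr(ae^{\mathcal F_u})$, taken in degree $k+1$, gives $\di S_k=(k+1)T_{k+1}$. Thus $\di S_k=(k+1)\partial S_{k+1}$.

Let $S_{q,k}$ be the part of $S_k$ of form degree $q$. It vanishes unless $q\equiv k\bmod2$. Define
\[
\ch_{q,k}(p)=k!\,\Phi\operatorname{Re}\big((2\pi\iu)^{(k-q)/2}S_{q,k}\big).
\]
We obtain
\begin{equation}\label{descent}
\di\ch_{q,k}=\pm\partial\ch_{q+1,k+1},\qquad\partial\ch_{0,k}=0.
\end{equation}
Here and below the signs depend only on the degrees and on $n$. For $e=0$, $\ch_{0,k}(p)$ is the current \eqref{J}, which is therefore a cycle.

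\emph{Step 2: the map on $K$-theory.} For a family over the sphere $S^q$, the chain $\int_{S^q}\ch_{q,k}(p)$ is a cycle, by \eqref{descent} and Stokes' theorem. For $q=0$ we simply take $\ch_{0,k}(p)$. The homology class is additive under direct sums, and is invariant under smooth homotopies, again by \eqref{descent}. This defines $\ch:K_q(\A^n)\to\bigoplus_kH^n_k$. It commutes with $\tau$ and with the inclusion $\A^n\subset\A^{n+1}$.

Let $\beta$ be the Bott projection on $S^2$. The curvature of $p\otimes\beta$ is the sum of the curvatures of the factors, and the curvature of $\beta$ has integral $\pm2\pi\iu$. Hence $\int_{S^2}\ch_{2,k}(p\otimes\beta)=\pm\ch_{0,k}(p)$. So, up to sign, $\ch$ is compatible with the Bott isomorphism $K_0\cong K_2$.

\emph{Step 3: the boundary maps.} Write a chain in the first $n+1$ directions according to whether $n+1\in I$ or not. This gives the long exact sequence
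\begin{equation}\label{LES}
H^n_k\xrightarrow{1-\tau}H^n_k\to H^{n+1}_k\xrightarrow{\ \varpi\ }H^n_{k-1}\xrightarrow{1-\tau}H^n_{k-1},
\end{equation}
where $\varpi$ extracts the components with $n+1\in I$. In $K$-theory there is the Pimsner--Voiculescu exact sequence \cite{PV}
\begin{equation}\label{PV}
K_q(\A^n)\xrightarrow{1-\tau}K_q(\A^n)\to K_q(\A^{n+1})\xrightarrow{\ \Delta\ }K_{q-1}(\A^n)\xrightarrow{1-\tau}K_{q-1}(\A^n).
\end{equation}
We claim that $\varpi\circ\ch=\pm\ch\circ\Delta$ in each degree, for $q=1,2$.

The map $\Delta$ is the connecting map of the Toeplitz extension, which here has the following form. Let $\Pi_z$ be the projection onto $\{x_{n+1}\ge z\}$. An element $T\in\A^{n+1}$ lifts to the family $(\Pi_zT\Pi_z)_{z\in\Z}$. The ideal consists of the families concentrated near the cuts. It is identified with $\A^n\otimes\mathbb K(\ell^2\N)$, where $\mathbb K$ denotes the compact operators, by regarding $z$ as the $(n+1)$-th coordinate and $x_{n+1}-z$ as the index in $\N$.

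Represent a class in $K_q(\A^{n+1})$ by a family $p(\zeta',u)$ on $[0,1]^{q-1}\times[0,1]$, equal to $e$ near the boundary. Put $Y=[\partial_up,p]$, and solve
\[
\partial_uU=YU,\qquad\partial_uU_z=\Pi_zY\Pi_z\,U_z,\qquad U=U_z=1\ \text{ at }u=0.
\]
Then $p=UeU^*$, and $p^z=U_zeU_z^*$ is a lift of $p$. Up to sign, $\Delta([p]-[e])$ is the class of the family $(p^z|_{u=1})_z$, minus $[e]$.

The Dyson series converge in the smooth norms, uniformly in $z$. The difference $p^z-e$ is supported in $\{x_{n+1}\ge z\}$. By Duhamel's formula, $p^z-p$ and its derivatives in $\zeta$ decay rapidly as $x_{n+1}-z\to+\infty$. Put
\[
c=\int_{[0,1]^q}\ch_{q,k}(p),\qquad c_z=\int_{[0,1]^q}\ch_{q,k}(p^z),
\]
and let $c^{\ge z}$ be the restriction of $c$ to the faces with $x_{n+1}\ge z$. Then $\eta_z=c_z-c^{\ge z}$ is $O(w)$ and decays rapidly in $|x_{n+1}-z|$, uniformly in $z$. By \eqref{descent},
\begin{equation}\label{cut}
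\pm\int_{[0,1]^{q-1}}\ch_{q-1,k-1}(p^z|_{u=1})=\partial c_z=\partial c^{\ge z}+\partial\eta_z .
\end{equation}
Now project \eqref{cut} onto the hyperplane $x_{n+1}=z$, discarding the faces with $n+1\in I$, and sum over $z$. The projection is a chain map, and it commutes with $\Phi$. We examine the three resulting terms.

The left side becomes the Chern character of $\Delta([p]-[e])$, computed with the fibre $\hh\otimes\ell^2\N$. An identification $\hh\otimes\ell^2\N\cong\hh$ preserves traces and induces the stability isomorphism in $K$-theory, so this term represents $\pm\ch\Delta([p]-[e])$.

Since $c$ is a cycle, $\partial c^{\ge z}$ is, up to sign, the part of $c$ on the faces going from $z-1$ to $z$. The sum over $z$ is $\pm\tau\varpi c$, which is homologous to $\pm\varpi c$ by \eqref{LES}.

The last term becomes the boundary of an $O(w)$ chain. This proves the claim.

\emph{Step 4: induction.} The algebra $\A^0$ has the full corner $E\A^0E=\prod_{j,x}M_{w_j}(\C)$. So $K_1(\A^0)=0$, and the rank function identifies $K_0(\A^0)$ with $\tilde H_0^0$. This proves \eqref{iso} for $n=0$.

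We check that \eqref{LES} remains exact with $\tilde H$ in place of $H$. Only the two copies of $H^n_n$ and the group $H^{n+1}_{n+1}$ change, and two observations suffice.
\begin{enumerate}[label=(\alph*)]
\item If an integer-valued function equals $(1-\tau)g$, then it equals $(1-\tau)\lfloor g\rfloor$.
\item Any real function $f$ equals $(1-\tau)g$ for some possibly unbounded $g$. Hence $f$ is the sum of the integer-valued function $(1-\tau)\lfloor g\rfloor$ and of $(1-\tau)(g-\lfloor g\rfloor)$, where $g-\lfloor g\rfloor$ is bounded.
\end{enumerate}
Assume \eqref{iso} for $n$. By Step 3, the component of degree $n+1$ of the Chern character on $K_q(\A^{n+1})$ is integer-valued. So $\ch$ maps \eqref{PV} to the $\tilde H$-version of \eqref{LES}, and the diagram commutes up to signs depending on the degree. The five lemma gives \eqref{iso} for $n+1$ and $q=1,2$. Step 2 then gives it for $q=0$.

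For $n=d$ and $q=0$ this proves injectivity and describes the image. Observation (b) gives the integer-valued representatives in $H^w_0$.

\emph{Step 5: coarse graining.} By \eqref{J}, $J_\ell(p_j)$ is the image under $\Phi$ of a rapidly decaying simplicial cycle. The simplicial cycle of $\rho p_j$ is the push-forward of that of $p_j$ under $x\mapsto\lfloor x/2\rfloor$. Denote this push-forward by $\rho'$. Lemma \ref{homotopy}, applied to $\varphi=\Phi\rho'-\rho\Phi$, shows that $J_\ell(\rho p_j)-\rho J_\ell(p_j)$ is the boundary of a chain of norm $O(w_j)$. Hence $\ch$ commutes with $\Theta$.
\end{proof}

\end{document}
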